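\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\bR{\mathbb{R}}
\def\sech{\operatorname{sech}}
\def\artanh{\operatorname{artanh}}
\def\QED{\hfill{\bf Q.E.D.}\medskip}
\date{}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf Calibrations and area-minimizing hypercones\\ which are not algebraic}
\vskip 1.0truecm
{\bf Abstract}
\end{center}
We show that an area-minimizing cone of codimension one need not be algebraic. For all $p,q\geq1$ we give an embedded minimal hypersurface $S^p\times S^q\times S^1$ of the round sphere whose cone does not lie in the zero set of any non-zero polynomial. For this we continue the generating curve analytically to Lorentzian signature, where one of the spheres collapses and re-expands infinitely often. When $p$ and $q$ are large and differ by at most one, the cone is calibrated. As a result $\bR^N$ contains a non-algebraic area-minimizing hypercone for every $N\geq503$. The singularity is isolated if $N$ is odd or $N\geq7004$.

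\section{Introduction}

The singularities of an area-minimizing hypersurface are modelled on area-minimizing cones of codimension one, or hypercones for short. The first singular example is the Simons cone in $\bR^8$, which was shown to be minimizing by Bombieri, De Giorgi and Giusti \cite{BDG}. Further examples with homogeneous links were found by Lawson \cite{La} and Lawlor \cite{Law}. Cones over isoparametric hypersurfaces were treated by Ferus and Karcher \cite{FK} and by Tang and Zhang \cite{TZ}, and cones of singular matrices by Kerckhove and Lawlor \cite{KL}.

Each of these cones is {\it algebraic}, i.e.\ it is contained in the zero set of a non-zero real polynomial. For homogeneous links this was observed by Hsiang \cite{Hs}, who began the study of algebraic minimal cones, and for isoparametric links it is a theorem of M\"unzner \cite{Mu}. Complex analytic cones, which form the best understood class of minimizing cones, are all algebraic by Chow's theorem. So one is led to ask whether there is a Chow theorem in real codimension one:
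\begin{center}
{\it Is every area-minimizing hypercone algebraic?}
\end{center}
As far as we know this has remained open, with or without the assumption that the singularity is isolated.

We shall answer the question in the negative. If $\Sigma$ is a hypersurface of the unit sphere, we write $C(\Sigma)=\{rX: r\geq0,\ X\in\Sigma\}$. The cone is {\it area-minimizing} if its part in any ball about the origin has least mass among the compactly supported integral currents with the same boundary. Our main result is the following

\begin{theorem}\label{t1}
For all integers $p,q\geq1$ there is a smooth closed embedded minimal hypersurface $\Sigma_{p,q}\subset S^{p+q+2}$, diffeomorphic to $S^p\times S^q\times S^1$, with the following properties.

i) No non-zero polynomial on $\bR^{p+q+3}$ vanishes on $C(\Sigma_{p,q})$.

ii) The cone $C(\Sigma_{p,q})$ is area-minimizing if $p=q\geq250$, and also if $|p-q|=1$ and $p,q\geq3500$.
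\end{theorem}

\begin{corollary}\label{c1}
For every $N\geq503$ there is an area-minimizing hypercone in $\bR^N$ which is not algebraic. It can be chosen smooth away from the origin if $N$ is odd or $N\geq7004$.
\end{corollary}

We have not optimized these numbers, and we do not decide the question for $8\leq N\leq502$.

Equivariant minimal hypersurfaces of spheres have been studied since the work of Hsiang and Lawson \cite{HL}. Hsiang and Sterling \cite{HS} found inhomogeneous ones with stable cones. Embedded minimal hypersurfaces $S^p\times S^p\times S^1$ were constructed by Carlotto and Schulz \cite{CS} with a shooting argument, and extensions to unequal factors appear in later work of Lai and Wei and of Firester and Tsiamis. Thus the new assertions in Theorem \ref{t1} are (i) and (ii), and not the existence of a minimal hypersurface of this type. We nevertheless include a construction, because we need estimates on the shape of the generating curve.

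For (ii) we shall use the vanishing calibrations of Lawlor \cite{Law}. The squared norm of the second fundamental form of $\Sigma_{p,q}$ grows only linearly with the dimension, whereas Lawlor's method tolerates quadratic growth.

For (i) the difficulty is that the generating curve is a real analytic convex oval, for which no formula is available. We shall follow it into the complex domain, starting from a point at which it crosses a mirror of symmetry. There it becomes the trajectory of a damped relativistic oscillator, similar to the pulsating spherical membrane of Collins and Tucker \cite{CT}. We shall prove that this trajectory meets a fixed projective line at infinitely many points, which is impossible for an algebraic curve.

The plan is as follows. In section two, we reduce the minimal surface equation to an equation for curves and collect some formulae. In section three, we construct closed solutions and estimate their size and curvature. In section four, we describe the calibration. In section five, we give a criterion for an invariant cone to be non-algebraic. In section six, we prove Theorem \ref{t1} and its corollary, and in section seven, we discuss two examples.

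\section{Invariant hypersurfaces and some useful formulae}

Fix integers $p,q\geq1$ and put
\[
m=p+q+1\ .
\]
A curve $\gamma$ in $Q=\{(x,y,z)\in S^2: x>0,\ y>0\}$ generates the $m$-dimensional hypersurface
\[
\Sigma_\gamma=\{(xe,ye',z):\ (x,y,z)\in\gamma,\ e\in S^p,\ e'\in S^q\}\subset S^{m+1}\ .
\]
If $\gamma$ is smooth, simple and closed, then $\Sigma_\gamma$ is an embedded $S^p\times S^q\times S^1$. Let $\nu=(\nu_1,\nu_2,\nu_3)$ be a unit normal of $\gamma$ in $S^2$ and let $k$ be the geodesic curvature, so that $\nu'=-k\gamma'$. The principal curvatures of $\Sigma_\gamma$ are $k$, $-\nu_1/x$ and $-\nu_2/y$, with multiplicities $1$, $p$ and $q$. So $\Sigma_\gamma$ is minimal iff
\begin{equation}\label{min}
k=p\,\frac{\nu_1}{x}+q\,\frac{\nu_2}{y}\ ,
\end{equation}
i.e.\ iff $\gamma$ is a geodesic for the length element $x^py^q\,ds$. We call such curves {\it profile curves}. The second fundamental form $A$ of $\Sigma_\gamma$ satisfies
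\begin{equation}\label{sff}
|A|^2=k^2+p\,\frac{\nu_1^2}{x^2}+q\,\frac{\nu_2^2}{y^2}\ .
\end{equation}

We introduce Mercator coordinates on $Q$ by
\[
(x,y,z)=(\sech\sigma\cos\phi,\ \sech\sigma\sin\phi,\ \tanh\sigma)\ ,\qquad ds^2=\sech^2\sigma\,(d\phi^2+d\sigma^2)\ .
\]
Define $\phi_*\in(0,\pi/2)$ by $\tan^2\phi_*=q/p$ and put $w=\phi-\phi_*$. Then $w$ ranges over $(-w_-,w_+)$, where $w_-=\phi_*$ and $w_+=\pi/2-\phi_*$. We regard
\[
W=\cos^p\phi\,\sin^q\phi\ ,\qquad h=-W'/W=p\tan\phi-q\cot\phi
\]
as functions of $w$. Observe that
\begin{equation}\label{hp}
h(0)=0\ ,\qquad h'=\frac{p}{\cos^2\phi}+\frac{q}{\sin^2\phi}\geq(\sqrt p+\sqrt q)^2>m\ .
\end{equation}
The weighted length element is $W\sech^m\sigma\,\sqrt{dw^2+d\sigma^2}$. In terms of Euclidean arc length $t$ in the $(w,\sigma)$-plane, profile curves are therefore the solutions of
\begin{equation}\label{ode}
\dot w=\cos\vartheta\ ,\qquad \dot\sigma=\sin\vartheta\ ,\qquad
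\dot\vartheta=h(w)\sin\vartheta-m\tanh\sigma\cos\vartheta\ .
\end{equation}
With respect to the left normal, (\ref{min}) reads
\begin{equation}\label{kk}
k=\cosh\sigma\,\big(h(w)\sin\vartheta-(m-1)\tanh\sigma\cos\vartheta\big)\ .
\end{equation}
For graphs $\sigma=f(w)$ and $w=g(\sigma)$, the system (\ref{ode}) becomes
\begin{eqnarray}
(\arctan f')'=\frac{f''}{1+f'^2}&=&hf'-m\tanh f\ ,\label{ef}\\
\frac{g''}{1+g'^2}&=&m\tanh\sigma\,g'-h(g)\ ,\label{eg}
\end{eqnarray}
respectively. The line $w=0$ is a profile curve, and the reflection $\sigma\mapsto-\sigma$ maps profile curves to profile curves. Exchanging $(p,x)$ with $(q,y)$ changes the sign of $w$.

Three elementary facts will be used repeatedly. First, by (\ref{ef}) every critical point of a positive solution $f$ is a non-degenerate maximum. So such a solution has at most one critical point.

Second, suppose that $0\leq a<c$, that $f>0$ and $f'\leq0$ on $[a,c)$, and that $f(c)=0$. Integrating $(\arctan f')'\leq h(a)f'$ over this interval, we get
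\begin{equation}\label{turn}
h(a)f(a)\leq\pi/2\ .
\end{equation}

Third, Sturm comparison with $\cos(\sqrt\lambda\,t)$, for $\lambda>0$, shows that
\begin{equation}\label{sturm}
u>0\ \text{ and }\ u''\leq-\lambda u\ \text{ on }[0,\ell),\quad u'(0)\leq0
\qquad\Longrightarrow\qquad \ell\leq\frac{\pi}{2\sqrt\lambda}\ .
\end{equation}

\section{Closed profile curves}

\subsection{Existence}

For $0<c<w_+$, let $\gamma_c$ be the solution of (\ref{ode}) with initial value $(w,\sigma,\vartheta)=(c,0,\pi/2)$.

\begin{lemma}\label{l1}
The curve $\gamma_c$ reaches the line $w=0$ and crosses it transversally. Up to the first crossing it is a graph $\sigma=f(w)$, with $f$ smooth and positive on $[0,c)$. The functions
\[
S_+(c)=f(0)\ ,\qquad \Theta_+(c)=-\arctan f'(0)
\]
are continuous, and they have the following behaviour.

i) As $c\to0$, $S_+$ has a positive limit and $\Theta_+\to\pi/2$.

ii) As $c\to w_+$, $S_+\to0$ and $\Theta_+$ is eventually negative.
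\end{lemma}

{\it Proof:} Since $\dot\vartheta(0)=h(c)>0$, there is a maximal interval $(0,T)$ on which $w>0$, $\sigma>0$ and $\cos\vartheta<0$. This part of the curve is a graph $\sigma=f(w)$ over an interval $(a,c)$, and $f'\to-\infty$ as $w\to c$.

The function $D=wf'-f$ is negative near $c$, and $D'=wf''$. At a zero of $D$, (\ref{hp}) and (\ref{ef}) give
\[
f''=(1+f'^2)\Big(\frac hw f-m\tanh f\Big)>0\ .
\]
On the other hand $D'\leq0$ at the largest zero of $D$. So there is no zero. Hence $f'<f/w$, and $f/w$ is decreasing.

Where $f'<0$ we have $f''<0$. It follows that $f'$ is bounded below near $a$, and that $f$ is bounded. As $f$ has at most two intervals of monotonicity, $T$ is finite. If $a$ were positive, then $f(a)$ would be positive and $f'$ would be bounded near $a$, contrary to the maximality of $T$. So $a=0$. The crossing is transversal because $w=0$ is itself a profile curve. If $f(0)=0$, then $f'(0)=\lim f/w>0$ and
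\[
hf'-m\tanh f=(h'(0)-m)f'(0)\,w+o(w)\ .
\]
This would make $D$ positive for small $w$. Therefore $f(0)>0$. Transversality also gives the continuity of $S_+$ and $\Theta_+$.

To show (i), we linearize along $w=0$. As $c\to0$, the function $w(t)/c$ converges in $C^1$ on compact intervals to the solution of
\[
\ddot\omega=m\tanh t\,\dot\omega-h'(0)\,\omega\ ,\qquad \omega(0)=1\ ,\quad\dot\omega(0)=0\ .
\]
While $\omega>0$, the function $\dot\omega\sech^mt$ is strictly decreasing, so $\dot\omega<0$ and $\ddot\omega\leq-h'(0)\omega$. Hence $\omega$ has a first zero $t_0>0$, which is simple. Thus $S_+\to t_0$ and $\Theta_+\to\pi/2$.

To show (ii), fix $0<w_1<w_2<w_+$. Suppose that $c>w_2$ and that $f'\leq0$ on $[w_1,c)$. By (\ref{turn}) there is a $\beta>0$, independent of $c$, such that $m\tanh f\geq\beta f$ on this interval. Then (\ref{ef}) gives $(Wf')'\leq-\beta Wf$, and so
\[
-Wf'\geq\beta f(w_2)\int_{w_1}^{w_2}W\qquad\text{on }[w_2,c)\ .
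\]
Dividing by $W$ and integrating, we find
\[
1\geq\beta\int_{w_1}^{w_2}W\ \int_{w_2}^{c}\frac1W\ .
\]
Since $p\geq1$, the last integral diverges as $c\to w_+$. So for $c$ close to $w_+$ the function $f$ has a critical point $w_*>w_1$. Then $f'>0$ on $[0,w_*)$, which means that $\Theta_+(c)<0$. Moreover (\ref{turn}) gives $S_+(c)<f(w_*)\leq\pi/(2h(w_1))$. As $h(w_1)\to\infty$ when $w_1\to w_+$, this proves (ii). \QED

\leftline{\bf Definition}
An {\it oval} is a smooth closed profile curve of the form $\{|\sigma|=f(w),\ -c'\leq w\leq c\}$, where $c,c'>0$, and $f$ is smooth and positive on $(-c',c)$ and vanishes at the end points.
\vskip 0.3cm

An oval is simple and meets $\sigma=0$ orthogonally. We denote by $w_*$ the unique critical point of $f$ and put $H=f(w_*)$.

\begin{proposition}\label{p1}
An oval exists for all $p,q\geq1$. If $p=q$, there is one with $w_*=0$.
\end{proposition}

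{\it Proof:} Apply Lemma \ref{l1} with $p$ and $q$ exchanged. This gives functions $S_-(c')$ and $\Theta_-(c')$ on $(0,w_-)$, with the same properties, for the arcs which leave $(-c',0)$ vertically. The two arcs join to a single solution iff
\[
G(c,c')=\big(S_+(c)-S_-(c'),\ \Theta_+(c)+\Theta_-(c')\big)
\]
vanishes. In that case reflection in $\sigma=0$ completes them to an oval. If $p=q$, we take $c=c'$ to be a zero of $\Theta_+$, and then $w_*=0$.

In general, for small $\delta>0$ let $c_\pm$ be the least parameter at which $S_\pm=\delta$. Then $S_\pm>\delta$ on $(0,c_\pm)$, and $c_\pm\to w_\pm$ as $\delta\to0$. Fix $\delta$ so that $\Theta_\pm(c_\pm)<0$. The infimum of $\Theta_\pm$ on $(0,c_\pm]$ exceeds $-\pi/2$. So for small $c_0>0$, the second component of $G$ is positive on the two sides $c=c_0$ and $c'=c_0$ of the rectangle $[c_0,c_+]\times[c_0,c_-]$. At the corner $(c_+,c_-)$, $G$ lies on the negative vertical axis. The first component of $G$ is negative on the rest of the side $c=c_+$ and positive on the rest of the side $c'=c_-$. Therefore $G$ winds once round the origin along the boundary, and it has a zero in the rectangle. \QED

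Exchanging $p$ and $q$ if necessary, {\it we assume from now on that} $w_*\geq0$.

\subsection{The shape of an oval}

On the arc from $(c,0)$ to $(w_*,H)$ we can write $w=g(\sigma)$, with $g>0$ and $g'\leq0$ on $[0,H)$. So (\ref{eg}) and (\ref{sturm}) imply that
\begin{equation}\label{height}
H\leq\frac{\pi}{2\sqrt\lambda}\qquad\text{whenever }h'\geq\lambda>0\text{ on }[0,c]\ .
\end{equation}
The next lemma supplies the hypothesis that will be needed in section five.

\begin{lemma}\label{l2}
At the point $(w,\sigma)=(c,0)$ of an oval, $x^2<p/m$.
\end{lemma}

{\it Proof:} Suppose not. Then $p/m\leq\cos^2\phi\leq p/(m-1)$ and $\sin^2\phi\leq(q+1)/m$ for $0\leq w\leq c$. On this interval we get
\[
h'\geq m-1+\frac{qm}{q+1}\geq\lambda:=\frac{3m-2}{2}\ ,\qquad
h^2\leq\frac{p}{q+1}\leq\frac{m-2}{2}\ .
\]
In particular $c\leq h(c)/\lambda$. Integrating (\ref{ef}) over $(w_*,c)$ and using (\ref{height}), we obtain
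\[
\frac\pi2=\int_{w_*}^c(m\tanh f-hf')\,dw\leq H\big(mc+h(c)\big)
\leq\frac{\pi}{2\sqrt\lambda}\Big(\frac m\lambda+1\Big)\sqrt{\frac{m-2}{2}}\ .
\]
This says that $(3m-2)^3\leq(m-2)(5m-2)^2$. But the left side exceeds the right side by $2m(m^2+8m-4)>0$. \QED

\begin{lemma}\label{l3}
An oval has positive geodesic curvature in $S^2$ with respect to its inward normal.
\end{lemma}

{\it Proof:} Traverse the upper half from $(c,0)$ to $(-c',0)$. By (\ref{kk}), $k>0$ at the two end points and at the top $(w_*,H)$. These points bound two open arcs. On each of them $\sin\vartheta$ has a fixed sign, and $y/x=\tan\phi$ has negative derivative.

Suppose that $k=0$ at a point of one of the arcs. There $\nu'=0$ and $q\nu_2/y=-p\nu_1/x$. Differentiating (\ref{min}), and computing the component of $\nu$ along $\partial_\phi$, we find
\[
k'=\frac{p\nu_1}{x}\Big(\log\frac yx\Big)'\ ,\qquad
\langle\nu,\partial_\phi\rangle=x\nu_2-y\nu_1=-\Big(1+\frac pq\Big)y\,\nu_1\ .
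\]
Now $\langle\nu,\partial_\phi\rangle$ has the sign of $-\sin\vartheta$, and hence so has $k'$. Thus on each arc all the zeros of $k$ are simple and are crossed in the same direction. Since $k$ is positive at both ends of the arc, there are none. \QED

\begin{lemma}\label{l4}
Let $\gamma$ be an oval.

i) If $p=q\geq250$ and $w_*=0$, then $|A|^2\leq14m$ on $\Sigma_\gamma$.

ii) If $|p-q|=1$ and $p,q\geq3500$, then $|A|^2\leq196m$ on $\Sigma_\gamma$.

In both cases $x^2,y^2\geq0.41$ on $\gamma$.
\end{lemma}

{\it Proof:} Put $\epsilon=m^{-1/2}$. We have $m\geq501$ in case (i) and $m\geq7002$ in case (ii). In both cases $|\phi_*-\pi/4|<10^{-4}$, and (\ref{hp}) gives $h'\geq2(m-2)\geq1.99m$ everywhere. It also gives
\begin{equation}\label{hup}
h'\leq\frac{2m}{\sin^22\phi}\leq2.1m\qquad\text{for }|\phi-\pi/4|\leq0.08\ .
\end{equation}
By (\ref{height}), $H\leq1.12\epsilon\leq0.051$. So $\tanh f\geq0.99f$ and $\cosh^2f\leq1.003$. On $(-c',0]$ and on $[w_*,c)$ we have $hf'\leq0$, and therefore $f''\leq-0.99mf$. Applying (\ref{sturm}) to the left of $0$ and to the right of $w_*$, we get
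\[
c'\leq1.58\epsilon\ ,\qquad c-w_*\leq1.58\epsilon\ .
\]

In case (ii) we must also bound $w_*$. From (\ref{turn}), $mHw_*\leq\pi/3.98\leq0.79$. Integrating (\ref{ef}) over $(-c',w_*)$ and using (\ref{hup}) on $[-c',0]$, we find
\[
\frac\pi2\leq mH(c'+w_*)+|h(-c')|\,H\leq0.79+3.1\,mHc'\ .
\]
Hence $mHc'\geq1/4$, so that $w_*\leq3.16c'$ and $c\leq6.6\epsilon$.

We have shown that $|w|\leq L\epsilon$ on $\gamma$, with $L=1.58$ in case (i) and $L=6.6$ in case (ii). In either case $|\phi-\pi/4|\leq0.08$ on $\gamma$. This implies $x^2,y^2\geq0.41$, so the last two terms of (\ref{sff}) add up to at most $1.3m$. Finally (\ref{kk}) and (\ref{hup}) give
\[
k^2\leq\cosh^2\sigma\,(h^2+m^2\sigma^2)\leq1.003\big((2.1L)^2+1.12^2\big)m\ .
\]
The right side is less than $12.4m$ in case (i) and less than $194m$ in case (ii). \QED

\section{A calibration}

The following is a simple explicit case of Lawlor's curvature criterion \cite{Law}. We include the proof in order to fix the constants.

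\begin{proposition}\label{p2}
Let $\Sigma\subset S^n$, $n\geq3$, be a closed embedded minimal hypersurface with unit normal $\nu$. Suppose that $|A|^2\leq\alpha$, where
\begin{equation}\label{crit}
32\alpha+8\leq n^2\ .
\end{equation}
Suppose also that the map $(X,t)\mapsto(X+t\nu(X))/\sqrt{1+t^2}$ is injective for $X\in\Sigma$ and $|t|\leq\sqrt8/n$. Then $C(\Sigma)\subset\bR^{n+1}$ is area-minimizing, and so is $C(\Sigma)\times\bR$.
\end{proposition}

{\it Proof:} Let $U$ be the set of points $rX+u\nu(X)$ with $r>0$ and $|u|\leq\sqrt8\,r/n$. Put $t=u/r$ and $s=n^2t^2/8\in[0,1]$. If $\kappa_i$ are the principal curvatures of $\Sigma$ and $e^i$ is a corresponding orthonormal coframe, the Euclidean metric on $U$ is
\[
dr^2+du^2+r^2\sum_i(1-t\kappa_i)^2(e^i)^2\ .
\]
Here $|t\kappa_i|\leq1/2$ by (\ref{crit}), so $(r,u,X)$ are smooth coordinates. Define
\[
\psi=\frac1n\,r^n(1-s)\,d{\rm vol}_\Sigma
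\]
on $U$, and $\psi=0$ elsewhere. The Cartesian coefficients of $\psi$ are homogeneous of degree one and vanish on $\partial U$. So $\psi$ is a Lipschitz form on $\bR^{n+1}$. On $U$, the $n$-form $\Phi=d\psi$ has norm given by
\[
|\Phi|^2=\frac{\big(1-(1-\frac2n)s\big)^2+\frac s2}{\prod_i(1-t\kappa_i)^2}\ .
\]
The numerator is convex in $s$, and so it is at most $1-(\frac12-\frac4{n^2})s$. For the denominator we use $\sum\kappa_i=0$ and the inequality $\log(1-a)\geq-a-a^2$, valid for $|a|\leq1/2$. These give
\[
\prod_i(1-t\kappa_i)^2\geq e^{-2\alpha t^2}\geq1-\frac{16\alpha}{n^2}\,s\ .
\]
By (\ref{crit}), $|\Phi|\leq1$ almost everywhere. Near $C(\Sigma)\setminus\{0\}$ the form $\Phi$ is smooth, and it restricts to the volume form of the cone.

The mollifications $\Phi_\delta$ of $\Phi$ are smooth and exact, and $|\Phi_\delta|\leq1$. Let $C_R$ be the part of the cone in the ball of radius $R$, and let $T$ be a compactly supported integral current with $\partial T=\partial C_R$. By dominated convergence,
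\[
{\rm Vol}(C_R)=\lim_{\delta\to0}\int_{C_R}\Phi_\delta=\lim_{\delta\to0}T(\Phi_\delta)\leq{\bf M}(T)\ .
\]
The same argument applies to $C(\Sigma)\times\bR$, with $\Phi$ replaced by its wedge product with the unit one-form on $\bR$. \QED

\section{Profile curves at imaginary angles}

In this section the profile curve need not be closed.

\begin{proposition}\label{p3}
Let $\gamma$ be a profile curve which meets $z=0$ orthogonally at a point where $x^2<p/m$. Then no non-zero polynomial vanishes on $C(\Sigma_\gamma)$.
\end{proposition}

For the proof we use Mercator coordinates about the $x$-axis,
\[
(x,y,z)=(\tanh\xi,\ \sech\xi\cos\theta,\ \sech\xi\sin\theta)\ .
\]
The weighted length element is $V(\xi)\cos^q\theta\,\sqrt{d\xi^2+d\theta^2}$, where
\begin{equation}\label{VV}
V(\xi)=\tanh^p\xi\,\sech^{q+1}\xi\ ,\qquad
\frac{V'}{V}=\frac{p-m\tanh^2\xi}{\tanh\xi}\ .
\end{equation}
Since $p$ is a positive integer, $V$ is real analytic on the whole line and $V^2$ is even. Near the given point, $\gamma$ is a graph $\xi=\xi(\theta)$ with
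\begin{equation}\label{exi}
\frac{\xi''}{1+\xi'^2}=q\tan\theta\ \xi'+\frac{V'}{V}(\xi)\ ,\qquad
\xi(0)=\xi_0>0\ ,\quad\xi'(0)=0\ .
\end{equation}
The hypothesis says that $\kappa:=(V'/V)(\xi_0)$ is positive. By (\ref{VV}), $V'/V\geq\kappa$ on $(0,\xi_0]$.

The solution of (\ref{exi}) is even and extends holomorphically to a disc about $\theta=0$. So $\eta(\tau)=\xi(i\tau)$ is real for small real $\tau$, and
\begin{equation}\label{eeta}
\frac{\ddot\eta}{1-\dot\eta^2}=-q\tanh\tau\ \dot\eta-\frac{V'}{V}(\eta)\ .
\end{equation}
This equation is singular at $\eta=0$, where the sphere $S^p$ collapses. We shall now see that its solution is not.

\begin{lemma}\label{l5}
The function $\eta$ extends to a real analytic function on $[0,\infty)$, and the extension has arbitrarily large zeros.
\end{lemma}

{\it Proof:} Put $v=\dot\eta$ and $\mu=(1-v^2)/V(\eta)^2$. For small $\tau$, (\ref{eeta}) gives
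\begin{equation}\label{reg}
\dot\eta=v\ ,\qquad
\dot v=-\mu V(\eta)\big(V'(\eta)+q\tanh\tau\ V(\eta)\,v\big)\ ,\qquad
\dot\mu=2q\tanh\tau\ v^2\mu\ .
\end{equation}
This system is real analytic for all real values of $(\tau,\eta,v,\mu)$. Consider its maximal forward solution with initial value $(\xi_0,0,V(\xi_0)^{-2})$. Differentiation shows that $v^2+\mu V(\eta)^2$ is constant, and so
\begin{equation}\label{cons}
v^2+\mu V(\eta)^2=1\ .
\end{equation}
The last equation of (\ref{reg}) shows that $\mu$ is positive and non-decreasing. Hence
\[
|v|\leq1\ ,\qquad \mu(0)\leq\mu\leq\mu(0)e^{2q\tau}\ ,\qquad V(\eta)^2\leq V(\xi_0)^2\ .
\]
As $V^2$ is even and has positive derivative at $\xi_0$, the last inequality prevents $\eta$ from leaving $[-\xi_0,\xi_0]$. So the solution exists, and is real analytic, for all $\tau\geq0$.

Suppose that $\eta$ has no zero on $[T,\infty)$. The system is invariant under $(\eta,v)\mapsto(-\eta,-v)$, so we may assume that $0<\eta\leq\xi_0$ there. Then $|v|<1$ by (\ref{cons}), and (\ref{eeta}) holds on $[T,\infty)$. Integrating it, we get
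\[
\artanh v(\tau)\leq\artanh v(T)-q\int_T^\tau\tanh\rho\ \dot\eta(\rho)\,d\rho-\kappa(\tau-T)\ .
\]
An integration by parts shows that the integral is bounded in absolute value by $3\xi_0$. Therefore $v\to-1$ as $\tau\to\infty$, which contradicts the boundedness of $\eta$. \QED

{\it Proof of Proposition \ref{p3}:} We first show that no non-zero homogeneous polynomial $F(x,y,z)$ vanishes on $\gamma$. Suppose that there is one. Since $x>0$ on $\gamma$, we may assume that $F$ is not divisible by $x$. For small real $\theta$,
\[
F(\sinh\xi(\theta),\cos\theta,\sin\theta)=0\ .
\]
The same identity then holds for small complex $\theta$. We set $\theta=i\tau$ and continue analytically by Lemma \ref{l5}. This gives
\[
F(\sinh\eta(\tau),\cosh\tau,i\sinh\tau)=0\qquad\text{for all }\tau\geq0\ .
\]
At every zero $\tau$ of $\eta$ we obtain $F(0,1,i\tanh\tau)=0$. So the non-zero polynomial $F(0,1,\cdot)$ has infinitely many roots, which is absurd.

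Now let $P$ be a polynomial which vanishes on $C(\Sigma_\gamma)$. Its homogeneous components also vanish on the cone, so we may take $P$ to be homogeneous. For any $e\in S^p$ and $e'\in S^q$, the polynomial $F(x,y,z)=P(xe,ye',z)$ vanishes on $\gamma$ and is therefore zero. Every point of $\bR^{p+q+3}$ has the form $(xe,ye',z)$. Hence $P=0$. \QED

\section{Proof of Theorem \ref{t1}}

Let $\gamma$ be an oval given by Proposition \ref{p1}, with $w_*=0$ if $p=q$, and put $\Sigma_{p,q}=\Sigma_\gamma$. This is a closed embedded minimal hypersurface diffeomorphic to $S^p\times S^q\times S^1$. The statement of the theorem is symmetric in $p$ and $q$, so the normalization $w_*\geq0$ is harmless. By Lemma \ref{l2}, $\gamma$ satisfies the hypothesis of Proposition \ref{p3}. This proves (i).

For (ii) we apply Proposition \ref{p2} with $n=m+1$. By Lemma \ref{l4} we can take $\alpha=14m$ with $m\geq501$, or $\alpha=196m$ with $m\geq7002$. Then $32\alpha+8$ equals $448m+8$ or $6272m+8$, respectively, and (\ref{crit}) holds.

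It remains to check injectivity. Define $\rho\in(0,\pi/2)$ by $\tan\rho=2\sqrt8/n$. Lemma \ref{l3} and (\ref{crit}) give
\[
0<k\leq\sqrt\alpha<\cot\rho\ .
\]
We use the spherical form of Blaschke's rolling theorem \cite{Ka}: a smooth simple closed curve in $S^2$ with $0<k\leq\cot\rho$ bounds a convex domain, and this domain contains every disc of radius $\rho$ which is tangent to the curve from the inside. By convexity, the open discs of radius $\rho$ which are tangent from the outside also miss the curve. So a point at distance less than $\rho$ along a normal geodesic has the foot of that geodesic as its unique nearest point on $\gamma$. In particular the normal exponential map of $\gamma$ is injective up to distance $\arctan(\sqrt8/n)$.

This distance is less than $0.01$, while $x,y>0.6$ on $\gamma$. So the resulting band lies in $Q$. The normal exponential map of $\Sigma_\gamma$ is the product of that of $\gamma$ with the identity of $S^p\times S^q$. It is therefore injective in the same range, and (ii) follows. \QED

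{\it Proof of Corollary \ref{c1}:} For odd $N\geq503$, take $p=q=(N-3)/2$. For even $N\geq7004$, take $q=(N-4)/2$ and $p=q+1$. For the remaining even $N$, take the product of the cone in $\bR^{N-1}$ with a line. It is minimizing by Proposition \ref{p2}. A polynomial which vanishes on it is zero on each slice $\bR^{N-1}\times\{t\}$ by Theorem \ref{t1}, and so it is zero. \QED

\section{Examples}

{\bf Example 1.} The smallest minimizing cone covered by Theorem \ref{t1} lies in $\bR^{503}$ and has link $S^{250}\times S^{250}\times S^1$. Part (i) needs no restriction on the dimension. For $p=q=1$ it gives an embedded minimal three-torus in $S^4$, of the type found in \cite{CS}, whose cone is not algebraic. All the links $\Sigma_{p,q}$ are connected and real analytic. So no non-zero polynomial vanishes even on a non-empty open subset of $C(\Sigma_{p,q})$.

{\bf Example 2.} The strict inequality in Proposition \ref{p3} cannot be relaxed. The curve $x^2=p/m$ is a profile curve orthogonal to $z=0$, and it generates the Clifford hypersurface
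\[
S^p\big(\sqrt{p/m}\big)\times S^{q+1}\big(\sqrt{(q+1)/m}\big)\ ,
\]
whose cone is a quadric. In this case $\xi_0$ is the point at which $V$ is maximal and $\eta$ is constant, so the sphere $S^p$ never collapses.

\end{document}
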